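# Triple junctions and Plateau's laws for brittle cracks in linearised elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the crack of an almost minimiser of the Griffith energy, in dimensions two and three, near every point where the elastic energy has small density. There the crack is a $C^{1,\beta}$ hypersurface or consists of three $C^{1,\beta}$ sheets meeting at $120^\circ$, except at isolated points where it is a bi-Hölder image of the tetrahedral cone. The elasticity tensor is arbitrary, and no connectedness or separation property is assumed.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The decay result. 4. Finite openings and regularity.

## 1. Introduction

This paper concerns the way in which brittle cracks branch. Let $\Omega\subset\mathbb R^n$ be open, with $n\in\{2,3\}$, and let $W$ be a positive definite quadratic form on symmetric matrices. The Griffith energy of a displacement $u$ and a closed crack $K$ in a set $B\subset\Omega$ is
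$$G(u,K;B):=\int_{B\setminus K}W(e(u))\,dx+\mathcal H^{n-1}(K\cap B),\qquad e(u)=\tfrac12(\nabla u+\nabla u^T).$$
We consider *almost minimisers* of $G$ (Definition 2.1). They include the minimisers of the weak formulation, whose jump sets are essentially closed by [CFI, CCI].

The two terms of $G$ are compared by the scale invariant quantity
$$\omega(x,r):=r^{1-n}\int_{B_r(x)\setminus K}W(e(u))\,dy .$$
At a crack tip $\omega$ is of order one. Where $\omega$ is small the surface term dominates, and one expects $K$ to obey Plateau's laws for soap films.

For the scalar Mumford–Shah energy this is known. Planar triple junctions were treated by Bonnet [Bon] and David [D1]. Ambrosio, Fusco and Hutchinson [AFH] showed that blow-ups at points where $\omega$ vanishes are minimal sets, and Lemenant [Lem] proved regularity near the minimal cones of $\mathbb R^3$. A basic tool in [D1, Lem] is to close the holes of $K$ with a level set of $u$. This relies on the coarea formula, which is not available for $e(u)$.

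For the Griffith energy, the known $\varepsilon$-regularity theorems concern cracks close to a hyperplane. They were proved for connected planar cracks in [BIL], for separating cracks in [LL1], and for general planar cracks in [FLS1]. Uniform rectifiability holds in every dimension [Lab]. The closest result on junctions is due to Labourie, Lemenant and Nahon [LLN]. For planar isotropic elasticity and a *connected* crack, they classify the blow-ups and show that $K$ is homeomorphic to a tripod near a triple point. To our knowledge, differentiability up to a junction was open even in that setting, and no regularity theorem at junctions was available for general cracks or in dimension three.

The model sets are the following. Let $2\le m\le n+1$, let $z\in\mathbb R^n$, and let $p_1,\dots,p_m\in\mathbb R^n$ satisfy $\sum_ip_i=0$ and $|p_i-p_j|=1$ for $i\ne j$. Set
$$U_i:=\{y:(y-z)\cdot(p_i-p_j)>0\text{ for all }j\ne i\},\qquad Z:=\mathbb R^n\setminus\bigcup_iU_i. \tag{1.1}$$
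We call $Z$ a *cone* with *vertex* $z$ and *chambers* $U_i$. It is of type $\mathbb P$, $\mathbb Y$ or $\mathbb T$ when $m=2$, $3$ or $4$. These are, respectively, a hyperplane, three half-hyperplanes at $120^\circ$, and the cone over the edges of a regular tetrahedron.

A point $x\in K$ is *of type* $\mathbb P$ or $\mathbb Y$ if, near $x$, the set $K$ is the image of a cone of that type with vertex $0$ under a $C^{1,\beta}$ diffeomorphism $\Phi$, where $\beta>0$, $\Phi(0)=x$ and $\nabla\Phi(0)=\mathrm{Id}$. In the plane this means one $C^{1,\beta}$ arc, or three such arcs meeting at $120^\circ$.

**Theorem 1.1.** *There are $\varepsilon_0,\gamma>0$, depending only on $n$, $W$ and the exponent $\alpha$ of Definition 2.1, with the following property. Let $(u,K)$ be an almost minimiser, and let $x_0\in K$ satisfy $\limsup_{r\to0}\omega(x_0,r)<\varepsilon_0$. Then one of the following holds.*

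1. *The point $x_0$ is of type $\mathbb P$ or $\mathbb Y$, and $\omega(x,r)=O(r^\gamma)$ as $r\to0$, uniformly for $x\in K$ near $x_0$.*
2. *$n=3$, and near $x_0$ the set $K$ is the image of a cone of type $\mathbb T$ under a bi-Hölder homeomorphism sending the vertex to $x_0$. All other points of $K$ near $x_0$ are as in (1).*

In particular, the set where $\limsup_{r\to0}\omega\ge\varepsilon_0$, which is $\mathcal H^{n-1}$-negligible by standard density estimates, is relatively closed. Outside it the crack has the structure of a soap film. At the isolated points in (2) we obtain less than in the scalar case: differentiability at the vertex is not proved (see Remark 4.4).

The proof builds on an idea of Chambolle and Crismale [CC]. Given a sequence with bounded energy, they sort the local rigid motions provided by Korn's inequality into classes, according to whether their differences diverge. The classes form a partition whose boundary is paid for by the cracks, and the sequence is compact once a piecewise rigid motion is subtracted.

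Here this idea replaces the coarea formula. If the rigid motions on the different sides of a junction diverge from each other, the limit crack bounds a partition. For such cracks we subtract a piecewise rigid motion, divide by the square root of the elastic energy, and obtain compactness a second time. The limit solves independent traction problems in wedges, and this gives decay of $\omega$. For large but finite openings, the first compactness argument only shows that $\omega$ stays small. This is enough to sort the rigid motions at all scales, so the original crack also bounds a partition and the decay applies to it.

The method also gives a criterion at a single scale. We write $d_{x,r}(K,Z)\le\varepsilon$ if $K\cap B_r(x)$ lies within distance $\varepsilon r$ of $Z$, and $Z\cap B_r(x)$ within distance $\varepsilon r$ of $K$.

**Theorem 1.2.** *There are $\varepsilon,\gamma,C>0$, depending only on $n,W,\alpha$, with the following property. Let $(u,K)$ be an almost minimiser with constant $\Lambda$, let $x_0\in K$ and $B_r(x_0)\subset\Omega$, and let $Z$ be a cone of type $\mathbb Y$ with vertex $x_0$. Let $a^i$ be the rigid motion closest to $u$ in $L^2(B_{r/8}(x_0+rp_i/2))$. Assume that*
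$$d_{x_0,r}(K,Z)\le\varepsilon,\qquad\Lambda r^\alpha\le\varepsilon,\qquad|a^i-a^j|\ge\varepsilon^{-1}\sqrt r\ \text{ in }B_r(x_0)\text{ for }i\ne j .$$
*Then every $x\in K\cap B_{r/2}(x_0)$ is of type $\mathbb P$ or $\mathbb Y$ and satisfies $\omega(x,s)\le C(s/r)^\gamma$ for $s\le r/2$. At least one of these points is of type $\mathbb Y$.*

Several other ingredients are borrowed. The route from energy decay to Taylor's theorem, and the use of stopping balls, follow [Lem]. The growth of the normalised opening at small scales is exploited in [D1, Lem, FLS1]. We use compactness modulo rigid motions in the form proved for almost minimisers in [LL2].

Section 2 collects the known results we need and proves a lemma on wedges. Section 3 constructs the partitions and establishes the decay. Section 4 treats finite openings and proves the two theorems.

## 2. Preliminaries

### 2.1. Basic notation

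Constants $c,C>0$ depend only on $n,W,\alpha$, unless stated otherwise. We write $B_r=B_r(0)$ and set $e(u)=0$ on $K$. A *rigid motion* is an affine map with skew-symmetric gradient.

We use Korn's inequality in the following form. Let $A$ be open and convex with diameter $s$, and let $v\in H^1_{\rm loc}(A;\mathbb R^n)$ with $e(v)\in L^2(A)$. Then $v\in H^1(A)$ and, for some rigid motion $a$,
$$s^{-1}\|v-a\|_{L^2(A)}+\|\nabla(v-a)\|_{L^2(A)}\le C\|e(v)\|_{L^2(A)} .$$
Here $C$ depends only on the ratio of $s$ to the inradius of $A$.

In (1.1) we have $|p_i|<1$ and $p_i\cdot(p_i-p_j)=\frac12$. On $U_i$ the function $\operatorname{dist}(y,Z)=\min_{j\ne i}(y-z)\cdot(p_i-p_j)$ is concave, and
$$\operatorname{dist}(y+tp_i,Z)=\operatorname{dist}(y,Z)+t/2\qquad(y\in U_i,\ t\ge0). \tag{2.1}$$
Any two chambers have a common face. Finally,
$$\text{if $B_r(x)$ meets four chambers, then }|x-z|<\sqrt3\,r. \tag{2.2}$$
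Indeed, in that case $|(x-z)\cdot(p_i-p_j)|<r$ for the six pairs $i<j$, and the squares of these numbers add up to $2|x-z|^2$.

### 2.2. Almost minimisers

A *pair* $(u,K)$ consists of a relatively closed set $K\subset\Omega$ and a function $u\in H^1_{\rm loc}(\Omega\setminus K;\mathbb R^n)$. The set $K$ is *reduced* if it is the support of the restriction of $\mathcal H^{n-1}$ to $K$.

Let $B\Subset\Omega$ be a ball. Following [Bon], a relatively closed set $L$ is a *competitor for $K$ in $B$* if $L\setminus B=K\setminus B$, and any two points of $\Omega\setminus(B\cup K)$ in different components of $\Omega\setminus K$ lie in different components of $\Omega\setminus L$. A pair $(v,L)$ is a competitor for $(u,K)$ if, in addition, $v=u$ outside $B$.

**Definition 2.1.** Fix $\alpha\in(0,1]$. A pair $(u,K)$ with locally finite energy and $K$ reduced is an *almost minimiser* with constant $\Lambda\ge0$ if
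$$G(u,K;B_r(x))\le G(v,L;B_r(x))+\Lambda r^{n-1+\alpha}$$
for every $B_r(x)\Subset\Omega$ and every competitor $(v,L)$ in this ball.

The condition on components restricts the competitors, so it enlarges the class of almost minimisers. It is automatic when $L\supset K$. The rescaling $r^{-1/2}u(x+r\,\cdot)$ preserves $\omega$ and replaces $\Lambda$ by $\Lambda r^\alpha$.

The set $K$ is rectifiable [Lab]. By [FLS2, Theorem 2.3], if $x\in K$, $B_r(x)\subset\Omega$ and $\Lambda r^\alpha\le c$, then
$$c\,r^{n-1}\le\mathcal H^{n-1}(K\cap B_r(x))\le G(u,K;B_r(x))\le Cr^{n-1}. \tag{2.3}$$

**Theorem 2.2** ([LL2, Lemma 3.3 and Theorem 2.7]). *Let $(u_k,K_k)$ be almost minimisers in $\Omega_k$ with $\Lambda_k\to0$. Suppose that each compact subset of $\Omega$ lies in $\Omega_k$ for large $k$. Then there is an almost minimiser $(u,K)$ in $\Omega$ with $\Lambda=0$ such that, along a subsequence:*

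- *$K_k\to K$ locally in the Hausdorff sense;*
- *for each component $O$ of $\Omega\setminus K$ there are rigid motions $a_k^O$ with $u_k-a_k^O\to u$ in $L^2_{\rm loc}(O)$;*
- *$\int_BW(e(u_k))\to\int_BW(e(u))$ for each ball $B\Subset\Omega$.*

### 2.3. Minimal sets

**Theorem 2.3.** (a) ([D2, Theorem 1.9 and Section 10]) *Let $K\subset\mathbb R^n$ be closed, nonempty and reduced, with locally finite $\mathcal H^{n-1}$ measure. If $\mathcal H^{n-1}(K\cap B)\le\mathcal H^{n-1}(L\cap B)$ for every ball $B$ and every competitor $L$ in $B$, then $K$ is one of the cones (1.1).*

(b) ([Tay], in the form of [D3]) *Let $K$ be reduced and relatively closed in an open set $U\subset\mathbb R^3$, with locally finite $\mathcal H^2$ measure. Suppose that there are $C,\gamma>0$ such that*
$$\mathcal H^2(K\cap B)\le\mathcal H^2(\varphi(K\cap B))+Cs^{2+\gamma}$$
*for every closed ball $B\subset U$ of radius $s$ and every Lipschitz map $\varphi$ with $\varphi(B)\subset B$ and $\varphi=\mathrm{id}$ outside $B$. Then near each of its points $K$ is the image of a cone (1.1) under a $C^{1,\beta}$ diffeomorphism which sends the vertex to that point and has differential $\mathrm{Id}$ there.*

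(c) ([DDT, Theorem 1.1]) *There is $\eta_0\in(0,10^{-4}]$ with the following property. Let $K\subset\mathbb R^3$ be closed, with $0\in K$. Suppose that for all $x\in K$ and $B_r(x)\subset B_2$ there is a cone $Z'\ni x$ with $d_{x,r}(K,Z')\le\eta_0$. Then there are a cone $Z$ and a bi-Hölder embedding $f:B_{3/2}\to B_2$ with $B_1\subset f(B_{3/2})$ and $K\cap B_1\subset f(Z\cap B_{3/2})\subset K$.*

From now on $(u,K)$ is an almost minimiser.

**Definition 2.4.** Let $x\in K$. We call $(x,r)$ *good* if $B_{4r}(x)\subset\Omega$ and $d_{x,2r}(K,Z)\le\eta_0$ for some cone $Z\ni x$. We call $(x,r)$ *$\varepsilon$-small* if
$$B_{r/\varepsilon}(x)\subset\Omega,\qquad\Lambda(r/\varepsilon)^\alpha\le\varepsilon,\qquad\omega(x,s)\le\varepsilon\ \text{ for }r\le s\le r/\varepsilon .$$

**Lemma 2.5.** *If $(0,1)$ is $\frac1k$-small for $(u_k,K_k)$, then a subsequence of $K_k$ converges to a cone containing $0$. In particular, if $\varepsilon$ is small enough, every $\varepsilon$-small $(x,r)$ is good.*

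*Proof.* Theorem 2.2 gives a limit $(u,K)$ in $\mathbb R^n$ with $0\in K$ and $e(u)=0$. So $u$ is rigid on each component of $\mathbb R^n\setminus K$. If $L$ is a competitor for $K$ in $B$, the condition on components allows us to extend $u$ from $\mathbb R^n\setminus(B\cup K)$ to a locally rigid map on $\mathbb R^n\setminus L$. Hence Theorem 2.3(a) applies. ∎

### 2.4. A lemma on wedges

The next lemma belongs to the theory of corner singularities, see [KMR]. We give a direct proof for arbitrary $W$. It combines a translation argument as in [Sav] with a first order formulation in the manner of Stroh [Str].

**Lemma 2.6.** *Let $U$ be an open half-space, or the intersection of two open half-spaces with independent normals. Let $v\in H^1(U\cap B_R;\mathbb R^n)$ minimise $\int_{U\cap B_R}W(e(\cdot))$ among the fields equal to $v$ near $\partial B_R$. Then*
$$\lim_{r\to0}r^{1-n}\int_{U\cap B_r}W(e(v))\,dx=0 .$$

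*Proof.* By Korn's inequality and difference quotients, $v$ is smooth up to the flat parts of $\partial U$, with the usual scale invariant estimates. So we may assume that $0$ lies on the edge of $U$.

Replacing $v$ by $T^Tv(T\,\cdot)$ for an invertible matrix $T$ changes $W$ into another positive definite form. We may thus assume that $U=\{x_1>0,\ x_2>0\}$ and $R=1$. Put $\varrho:=(x_1^2+x_2^2)^{1/2}$. In this proof constants may depend on $v$, and statements about $x_3$ are void if $n=2$.

**Step 1: Bounds near the edge.** Take $\eta\in C_c^\infty(B_1;[0,1])$ with $\eta=1$ on $B_{3/4}$. For small $t>0$, the map $\Phi_t(x):=x+t\eta(x)(e_1+e_2)$ is a diffeomorphism of $B_1$ sending $U$ into $U$. Comparison of $v$ with $v\circ\Phi_t$ gives
$$\int_{U\cap B_1}W(e(v))\le\int_{\Phi_t(U\cap B_1)}W(e(v))+Ct .$$
So the energy of $v$ in $U\cap B_{1/2}\cap\{\min(x_1,x_2)<t\}$ is at most $Ct$.

By difference quotients along the edge, $\partial_3v$ and $\partial_3^2v$ are $H^1$ solutions of the same problem in smaller balls, so they obey the same bound. Apply the Sobolev inequality in $x_3$. For $w\in\{v,\partial_3v\}$, some $\varrho_0>0$ and all $|x_3|<\varrho_0$, we obtain
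$$\int_{\{\varrho<\varrho_0,\ 0<\min(x_1,x_2)<t\}}|e(w)|^2\,dx_1dx_2\le Ct. \tag{2.4}$$
Dividing by $t$ and using Fatou's lemma, we get
$$\int_0^{\varrho_0}\big(|e(v)(se_1)|^2+|e(v)(se_2)|^2\big)\,ds<\infty. \tag{2.5}$$

Let $x$ be a point of the edge near $0$. By (2.4) and Korn's inequality there are skew matrices $A_r$ with $\int_{U\cap B_r(x)}|\nabla w-A_r|^2\le Cr^{n-1}$. Then $|A_r-A_{2r}|\le Cr^{-1/2}$, and summation gives $|A_r|\le Cr^{-1/2}$. Thus $\int_{U\cap B_r(x)}|\nabla w|^2\le Cr^{n-1}$. The estimates away from the edge now give, near $0$,
$$|\nabla^lw|\le C_l\,\varrho^{1/2-l}\qquad(l\ge1). \tag{2.6}$$
In particular $\partial_3v$ is bounded near $0$.

**Step 2: Blow-up.** By (2.6), any sequence $r\to0$ has a subsequence along which $r^{1/2}(\nabla v)(r\,\cdot)$ converges to a gradient $\nabla v_0$. The convergence is smooth in $\overline U$ away from the edge. It also holds in $L^2(U\cap B_1)$, since $1/\varrho$ is integrable. The limit solves the equilibrium system and satisfies (2.6) and $\partial_3v_0=0$. By (2.5), $e(v_0)=0$ on both faces. It suffices to prove that $\nabla v_0=0$.

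Write the system as $(A_{11}\partial_1^2+A_{12}\partial_1\partial_2+A_{22}\partial_2^2)v_0=0$. The matrices $A_{22}$ and $A_{11}+sA_{12}+s^2A_{22}$, $s\in\mathbb R$, are positive definite. Hence $F:=(\partial_1v_0,\partial_2v_0)\in\mathbb R^{2n}$ satisfies
$$\partial_2F=\mathsf M\,\partial_1F,\qquad\mathsf M:=\begin{pmatrix}0&\mathsf I\\-A_{22}^{-1}A_{11}&-A_{22}^{-1}A_{12}\end{pmatrix},$$
and the real matrix $\mathsf M$ has no real eigenvalue. On the faces $\nabla v_0$ is skew and $\partial_3v_0=0$. So there $F$ is a multiple of the real vector $F_0:=(e_2,-e_1)$.

For $t\in\mathbb R$ and $\theta\in[0,1]$, set
$$H(t,\theta):=e^{t/2}F\big(e^t(1-\theta),e^t\theta\big),\qquad\mathsf L(\theta):=\int_0^\theta(\mathsf M-\mathsf I)\big((1-s)\mathsf I+s\mathsf M\big)^{-1}ds .$$
The function $H$ is bounded, together with its derivatives. The matrices $\mathsf L(\theta)$ are real and commute, and $e^{\mathsf L(1)}=\mathsf M$. The system becomes $\partial_\theta H=\mathsf L'(\theta)(\partial_t-\frac12)H$. Taking the Fourier transform in $t$, we find, as distributions in the dual variable $\tau$,
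$$\widehat H(\cdot,\theta)=e^{(i\tau-1/2)\mathsf L(\theta)}\widehat H(\cdot,0). \tag{2.7}$$

Write $H(\cdot,0)=gF_0$. Since $H(\cdot,1)$ is also a multiple of $F_0$, we get
$$\big(F_0\wedge e^{(i\tau-1/2)\mathsf L(1)}F_0\big)\,\widehat g=0 .$$
The smooth factor in brackets never vanishes. Otherwise $F_0$ would be an eigenvector of $e^{(i\tau-1/2)\mathsf L(1)}$, hence of its complex conjugate, and hence of their product $\mathsf M^{-1}$. This is impossible, because $F_0$ is real. Therefore $\widehat g=0$, and (2.7) gives $H=0$. ∎

## 3. The decay result

We first sort the local rigid motions of $u$ into classes. Then we prove that $\omega$ decays when different classes are separated by $K$.

### 3.1. Classes of rigid motions

Let $\delta(y):=\operatorname{dist}(y,K)$. For $y\notin K$, let $a_y$ be the rigid motion closest to $u$ in $L^2(B_{\delta(y)/2}(y))$. Then $a_y(y)$ is the mean of $u$ on this ball, and it depends continuously on $y$. For $x\in K$, put
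$$D(x,r):=\{y\in B_r(x):\delta(y)>r/10\}.$$
Two points of $D(x,r)$ are *related* if $\delta>r/20$ on the segment joining them.

**Lemma 3.1.** *Let $(x_0,s)$ be good, with cone $Z$, and put $q:=s^{1-n/2}\|e(u)\|_{L^2(B_{2s}(x_0))}$. Let $x\in K$, $B_r(x)\subset B_s(x_0)$ and $r\ge s/32$.*

(a) *Points $y,z\in D(x,r)$ are related if and only if they lie in the same chamber of $Z$. If they are related, then $|a_y-a_z|\le Cq$ on $B_s(x_0)$. If not, $\delta<r/100$ somewhere on $[y,z]$.*

(b) *If $B_r(x)\subset B_{s/2}(x_0)$, there is a map $y\mapsto y'$ from $D(x,r)$ to $D(x_0,s)$ such that*
$$[y,y']\subset B_s(x_0)\setminus K,\qquad|a_y-a_{y'}|\le Cq\ \text{ on }B_s(x_0).$$
*Moreover, $y,z$ are related if and only if $y',z'$ are.*

*Proof.* On $B_s(x_0)$ we have $|\delta-\operatorname{dist}(\cdot,Z)|\le2\eta_0s<r/100$. A segment joining different chambers meets $Z$. On a segment joining two points of $D(x,r)$ in one chamber, concavity gives $\delta>8r/100$.

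In the latter case, apply Korn's inequality in the balls defining $a_y$ and $a_z$, and in the $r/40$-neighbourhood of the segment. These convex sets lie in $B_{2s}(x_0)\setminus K$, and consecutive ones overlap in balls of radius $cs$. This proves (a).

For $y\in U_i$, set $y':=y+sp_i/2$. By (2.1), $y'\in D(x_0,s)\cap U_i$ and $\delta>r/20$ on $[y,y']$. The same argument proves (b). ∎

Thus being related is an equivalence relation in these balls. Let $N(x,r)$ be the number of classes. Define the *opening*
$$J(x,r):=r^{-1/2}\inf|a_y(\xi)-a_z(\xi)| .$$
The infimum is over $\xi\in B_r(x)$ and over unrelated $y,z\in D(x,r)$ lying in the same component of $\Omega\setminus K$, with $\inf\emptyset=+\infty$. In the situation of Lemma 3.1(b),
$$N(x,r)\le N(x_0,s),\qquad J(x,r)\ge\sqrt2\,\big(J(x_0,s)-C_0\,\omega(x_0,2s)^{1/2}\big). \tag{3.1}$$
We call $(x,r)$ *separated* if unrelated points of $D(x,r)$ lie in different components of $B_r(x)\setminus K$.

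**Lemma 3.2.** *Let $(x_0,r)$ be good. For $j\ge0$ set*
$$r_j:=2^{-j}r,\qquad g_j(y):=r_j^{1-n/2}\|e(u)\|_{L^2(B_{3r_j}(y))}.$$
*Let $y\in B_{r/8}(x_0)\setminus K$, and let $x\in K\cap B_{r/4}(x_0)$ be a point of $K$ nearest to $y$. Assume that $(x,s)$ is good for $\delta(y)<s\le r/4$. Then the component of $B_r(x_0)\setminus K$ containing $y$ contains a point $y^*\in D(x_0,r)$ such that*
$$|a_y(y)-a_{y^*}(y)|\le C\sum_{r_j>\delta(y)}g_j(y). \tag{3.2}$$
*If $y$ is a Lebesgue point of $u$, then also*
$$|u(y)-a_{y^*}(y)|\le C\sum_{j\ge0}g_j(y). \tag{3.3}$$

*Proof.* Let $j$ be the largest index with $r_j>\delta(y)$. Then $j\ge3$ and $y\in D(x,r_j)$. Apply Lemma 3.1(b) successively along
$$(x,r_j),\ (x,r_{j-1}),\ \dots,\ (x,r/4),\ (x_0,r),$$
and let $y^*$ be the last point obtained. Adding the estimates at the point $y$ gives (3.2).

Rigid motions have equal means on concentric balls. So, for $t\le\delta(y)/2$, Korn's inequality shows that the means of $u$ on $B_t(y)$ and $B_{t/2}(y)$ differ by at most $Ct^{1-n/2}\|e(u)\|_{L^2(B_t(y))}$. Summing over $t=2^{-l}\delta(y)$, $l\ge1$, gives (3.3). ∎

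By Fubini's theorem,
$$\|g_j\|_{L^2(B_{r/8}(x_0))}\le Cr_j\|e(u)\|_{L^2(B_{4r}(x_0))}. \tag{3.4}$$

**Lemma 3.3.** *The following holds if $\varepsilon_1$ is small enough. Let $x_0\in K$, and let $(x,s)$ be $\varepsilon_1$-small for all $x\in K\cap B_{r/4}(x_0)$ and $s\le r$. If $J(x_0,r)\ge1$, then $(x_0,r/8)$ is separated.*

*Proof.* All these $(x,s)$ are good, by Lemma 2.5. Let $O$ be a component of $B_{r/8}(x_0)\setminus K$. Consider the classes of $D(x_0,r)$ that lie in the same component of $\Omega\setminus K$ as $O$. Choose a point in each, and call the corresponding rigid motions $b_1,b_2,\dots$. Then $|b_i-b_j|\ge\sqrt r$ on $B_r(x_0)$ for $i\ne j$.

In (3.2) we have $B_{3r_j}(y)\subset B_{4r_j}(x)$, so $g_j(y)\le C(\varepsilon_1r_j)^{1/2}$. Hence for each $y\in O$ there is an index $i$ with
$$|a_y(y)-b_i(y)|\le C(\varepsilon_1r)^{1/2}\le\sqrt r/4 .$$
This index is unique, and by continuity it is constant on $O$. If $y\in O\cap D(x_0,r/8)$, Lemma 3.1 shows that it is the index of the class of $y'\in D(x_0,r)$. So all points of $O\cap D(x_0,r/8)$ are related. ∎

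We fix $\varepsilon_1\le\frac18$ so that Lemma 3.3 holds, every $\varepsilon_1$-small $(x,r)$ is good, and $C_0\sqrt{\varepsilon_1}\le\frac14$. By (3.1),
$$J(x,r/2)\ge J(x,r)\quad\text{if $(x,r)$ is $\varepsilon_1$-small and }J(x,r)\ge1. \tag{3.5}$$

### 3.2. Decay for separated cracks

**Proposition 3.4.** *There are $\varepsilon_2\in(0,\varepsilon_1]$ and $m_0\in\mathbb N$ with the following property. Let $(x,r)$ be $\varepsilon_2$-small and separated, with $N(x,r)\le3$. Let $E>0$ satisfy $\omega(x,4r)\le E$ and $\Lambda r^\alpha\le\varepsilon_2E$. Then*
$$\omega(x,2^{2-m}r)\le E/2\quad\text{for some }m\in\{1,\dots,m_0\}.$$

*Proof.* Otherwise there are counterexamples $(u_k,K_k)$, $E_k$ with $x=0$, $r=1$, $\varepsilon_2=1/k$ and $m_0=k$. Passing to a subsequence, $K_k$ converges to a cone $Z\ni0$ with chambers $U_i$. We may also assume that
$$\mu_k:=E_k^{-1}W(e(u_k))\,dx\ \overset*\rightharpoonup\ \mu\quad\text{in }B_4 .$$
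The failure of the conclusion gives
$$\mu(\overline B_s)\ge\tfrac12s^{n-1}\quad\text{for }s=2^{-j},\ j\ge0. \tag{3.6}$$

**Step 1: The partition.** For large $k$, Lemma 3.1 applies to $(0,1)$ with the cone $Z$. Along a subsequence, the set $I$ of indices $i$ for which $U_i$ meets $D_k(0,1)$ does not depend on $k$. It has at most three elements. By (2.1), it contains the index of every chamber meeting $B_{1/2}$. Thus in $B_{1/2}$ each chamber is described by at most two of the inequalities in (1.1).

For $i\in I$, choose a point of $D_k(0,1)\cap U_i$. Let $a_k^i$ be its rigid motion, and let $P_k^i$ be the component of $B_1\setminus K_k$ containing it. The sets $P_k^i$ are disjoint, because $(0,1)$ is separated. Set
$$v_k^i:=E_k^{-1/2}(u_k-a_k^i).$$

By convexity, each compact subset of $U_i\cap B_1$ lies in $P_k^i$ for large $k$. By Korn's inequality, a subsequence of $v_k^i$ converges to some $v^i$, weakly in $H^1_{\rm loc}(U_i\cap B_1)$ and strongly in $L^2_{\rm loc}(U_i\cap B_1)$. Lower semicontinuity gives
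$$\mu\ge\sum_{i\in I}\chi_{U_i}W(e(v^i))\,dx\quad\text{in }B_1. \tag{3.7}$$
By Korn's inequality again, $v^i\in H^1(U_i\cap B_1)$.

**Step 2: Compactness up to the crack.** For $x\in K_k\cap B_{1/4}$, set
$$\rho_k(x):=\sup\{s\in(0,1/\varepsilon_1]:\omega_k(x,s)>\varepsilon_1\},\qquad\sup\emptyset:=0 .$$
The elastic energy of $u_k$ tends to zero on bounded sets, so $\sup_x\rho_k(x)\to0$. For large $k$, the pair $(x,s)$ is $\varepsilon_1$-small, and hence good, whenever $\rho_k(x)<s\le\frac14$.

By Vitali's lemma, choose disjoint balls $B_{k,l}$, of radii $\rho_{k,l}$, among the nonempty balls $B_{\rho_k(x)}(x)$, so that the closed fivefold dilates $\widehat B_{k,l}$ cover all of the latter. By continuity of $\omega_k(x,\cdot)$,
$$\varepsilon_1\rho_{k,l}^{n-1}\le E_k\,\mu_k(B_{k,l}). \tag{3.8}$$

Let $Y_k:=B_{1/8}\setminus(K_k\cup\bigcup_l\widehat B_{k,l})$. If $y\in Y_k$ and $x\in K_k$ is nearest to $y$, then $|y-x|\ge\rho_k(x)$. So Lemma 3.2 applies. Together with Lemma 3.1(a), it gives $Y_k\subset\bigcup_iP_k^i$ and
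$$|v_k^i|\le CE_k^{-1/2}\sum_{j\ge0}g_{k,j}\quad\text{a.e. in }Y_k\cap P_k^i .$$
Each term $E_k^{-1/2}g_{k,j}$ is bounded in $L^\infty(B_{1/8})$, uniformly in $k$. By (3.4) its $L^2$ norm is at most $C2^{-j}$. Thus the functions $\chi_{Y_k\cap P_k^i}|v_k^i|^2$ are equi-integrable. Each compact subset of $B_{1/8}\setminus Z$ eventually lies in $Y_k$, and therefore
$$\chi_{Y_k\cap P_k^i}\,v_k^i\to\chi_{U_i}v^i\quad\text{in }L^2(B_{1/8}). \tag{3.9}$$

**Step 3: Comparison.** Fix $0<t<\rho$ with $\rho+2t<\frac18$ and $\mu(\partial B_\rho)=0$. Set
$$A:=\overline B_{\rho+t}\setminus B_\rho,\qquad A':=\overline B_{\rho+2t}\setminus B_{\rho-t}.$$
Let $\eta\in C_c^\infty(B_{\rho+t};[0,1])$ satisfy $\eta=1$ on $B_\rho$ and $|\nabla\eta|\le2/t$. Let $w^i\in C^\infty(\mathbb R^n;\mathbb R^n)$ for $i\in I$.

Let $V_k$ be the union of the balls $\widehat B_{k,l}$ that meet $A$, and let $L_k$ be the union of $K_k$ and the boundaries of these balls. The balls are centred on $K_k$, and only finitely many have radius above a given positive number. So $L_k$ is relatively closed. For large $k$ we have $V_k\subset A'$, and (3.8) gives
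$$\mathcal H^{n-1}(L_k\setminus K_k)\le CE_k\,\mu_k(A').$$

Define $z_k:=0$ in $V_k$, and elsewhere
$$z_k:=(1-\eta)u_k+\eta\sum_{i\in I}\chi_{P_k^i}\big(a_k^i+E_k^{1/2}w^i\big).$$
Since $L_k\supset K_k$, the pair $(z_k,L_k)$ is a competitor in $B_1$. The set $A\setminus(V_k\cup K_k)$ lies in $Y_k$, and on its intersection with $P_k^i$ we have
$$|e(z_k)|\le|e(u_k)|+E_k^{1/2}\big(|e(w^i)|+2t^{-1}|w^i-v_k^i|\big).$$

Use almost minimality and divide by $E_k$. Since $\Lambda_k/E_k\to0$, (3.9) yields
$$\mu(B_\rho)\le\sum_i\int_{U_i\cap B_\rho}W(e(w^i))+C\mu(A')+C\sum_i\int_{U_i\cap A}\Big(|e(w^i)|^2+\frac{|w^i-v^i|^2}{t^2}\Big).$$
By density this holds for all $w^i\in H^1(U_i\cap B_1)$. Take $w^i=v^i$ outside $B_\rho$ and let $t\to0$. We obtain
$$\mu(B_\rho)\le\sum_i\int_{U_i\cap B_\rho}W(e(w^i)).$$

In view of (3.7), each $v^i$ minimises its energy under perturbations supported in $B_\rho$, and
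$$\mu(B_\rho)=\sum_i\int_{U_i\cap B_\rho}W(e(v^i)).$$
Lemma 2.6 now gives $\mu(\overline B_s)=o(s^{n-1})$, which contradicts (3.6). ∎

## 4. Finite openings and regularity

We now remove the separation hypothesis. We call $x\in K$ *stable below $r$* if $(x,s)$ is $\varepsilon_2$-small for all $s\le r$, and
$$N(x,2^{-j}r)\le3,\qquad J(x,2^{-j}r)\ge1\qquad\text{for all }j\ge0 .$$

**Proposition 4.1.** *There is $\varepsilon_3\in(0,\varepsilon_2]$ with the following property. If $(x,r)$ is $\varepsilon_3$-small, $N(x,r)\le3$ and $J(x,r)\ge1/\varepsilon_3$, then $x$ is stable below $r$.*

*Proof.* Put $d:=2^{-(m_0+2)(n-1)}\varepsilon_2$.

**Step 1: Diverging rigid motions.** We claim that there is $M\ge1$ such that the conditions
$$(x,r)\text{ is $\varepsilon_2$-small},\quad N(x,r)\le3,\quad J(x,r)\ge M,\quad\Lambda r^\alpha\le M^{-1},\quad\omega(x,4r)\le d \tag{4.1}$$
imply $\omega(x,2^{2-m}r)\le d$ for some $m\in\{1,\dots,m_0\}$.

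Otherwise take counterexamples $(u_k,K_k)$ with $(x,r)=(0,1)$ and $M=k$. Theorem 2.2 gives a limit $(u,K)$ in $B_{1/\varepsilon_2}$ with $\Lambda=0$. For this limit $(0,1)$ is $\varepsilon_2$-small and $\omega(0,4)\le d$.

Let $y,z\in D(0,1)$ be unrelated for $K$. By the last assertion of Lemma 3.1(a), they are unrelated points of $D_k(0,1)$ for large $k$. Hence $N(0,1)\le3$.

Suppose that a path joins $y$ to $z$ in $B_1\setminus K$. It avoids $K_k$ for large $k$, so the pair $y,z$ enters the definition of $J_k(0,1)$. Let $O$ be the component of the complement of $K$ containing the path. By Theorem 2.2, the rigid motions of $u_k$ at $y$ and at $z$ both stay at bounded distance from $a_k^O$. This contradicts $J_k(0,1)\to\infty$.

Thus $(0,1)$ is separated for the limit. Proposition 3.4 gives $\omega(0,2^{2-m})\le d/2$ for some $m\le m_0$. The convergence of the elastic energies then contradicts the choice of $(u_k,K_k)$.

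**Step 2: Iteration.** Take $\varepsilon_3:=\min\{d,1/M\}$, so that (4.1) holds, and let $m$ be given by Step 1. For $2^{-m}r\le s\le4r$ we have
$$\omega(x,s)\le(4r/s)^{n-1}d\le\varepsilon_2 .$$
Hence $(x,s)$ is $\varepsilon_2$-small for $2^{-m}r\le s\le r$. By (3.1) and (3.5), the bounds $N\le3$ and $J\ge M$ persist at the radii $r/2,\dots,2^{-m}r$. So (4.1) holds with $2^{-m}r$ in place of $r$, and the argument can be repeated indefinitely. ∎

**Proposition 4.2.** *Let $x_0\in K$, and suppose that all points of $K\cap B_r(x_0)$ are stable below $r$. Then $x_0$ is of type $\mathbb P$ or $\mathbb Y$. Moreover, with $\gamma:=\alpha/m_0$,*
$$\omega(x,s)\le C(s/r)^\gamma\quad\text{for }x\in K\cap B_{r/2}(x_0),\ s\le r. \tag{4.2}$$

*Proof.* **Step 1: Proof of (4.2).** Let $x\in K\cap B_{r/2}(x_0)$. By Lemma 3.3, $(x,2^{-j}r)$ is separated for all $j\ge3$.

Start from $s_0:=r/8$, and apply Proposition 3.4 at the radius $s_l$ with $E=2^{-l\alpha}$. Inductively, this gives radii $s_{l+1}=2^{-m_l}s_l$, with $1\le m_l\le m_0$, such that
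$$\omega(x,4s_l)\le2^{-l\alpha},\qquad\Lambda s_l^\alpha\le\varepsilon_22^{-l\alpha}.$$
Consecutive radii are comparable and $s_l\ge2^{-lm_0}s_0$, so (4.2) follows.

**Step 2: Almost minimality of $K$ for $n=3$.** Let $B$ be a small closed ball near $x_0$, and let $\varphi$ be as in Theorem 2.3(b). We may assume that $B$ meets $K$. Then $B\subset B_s(x)$ for some $x\in K\cap B_{r/2}(x_0)$ and some $s$ comparable to the radius of $B$, with $16s=2^{-j}r$ and $j\ge3$.

Choose a point in each class of $D(x,16s)$. Let $b_i$ be their rigid motions, and $P_i$ the components of $B_{16s}(x)\setminus K$ containing them. These components are distinct by Step 1. By Lemma 3.2 and (3.4), they cover $B_{2s}(x)\setminus K$, and
$$\sum_i\int_{P_i\cap B_{2s}(x)}|u-b_i|^2\le Cs^{n+1}\omega(x,64s). \tag{4.3}$$

Using the Brouwer degree, set
$$b(y):=\sum_i\deg(\varphi,P_i,y)\,b_i(y),\qquad y\in B_{16s}(x)\setminus\varphi(K).$$
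This is well defined, since $\varphi(\partial P_i)\subset\varphi(K)\cup\partial B_{16s}(x)$. The map $b$ is locally rigid and equals $b_i$ on $P_i\setminus B$.

Similarly, let $O$ be a component of $\Omega\setminus K$. The function $\deg(\varphi,O\cap B_{2s}(x),\cdot)$ extends $\chi_O$ from $\Omega\setminus(B\cup K)$ to a locally constant function on $\Omega\setminus\varphi(K)$. Hence $\varphi(K)$ is a competitor for $K$ in $B_{2s}(x)$.

Take $\eta\in C_c^\infty(B_{2s}(x);[0,1])$ with $\eta=1$ on $B_s(x)$ and $|\nabla\eta|\le2/s$. Compare $(u,K)$ with $((1-\eta)u+\eta b,\varphi(K))$. By (4.3),
$$\mathcal H^{n-1}(K\cap B)\le\mathcal H^{n-1}(\varphi(K)\cap B)+Cs^{n-1}\big(\omega(x,64s)+\Lambda s^\alpha\big). \tag{4.4}$$
In view of (4.2), Theorem 2.3(b) applies near $x_0$. The tangent cone at $x_0$ is not of type $\mathbb T$, since that would give $N(x_0,s)=4$ for all small $s$.

**Step 3: The case $n=2$.** We apply Theorem 2.3(b) to $K\times\mathbb R$. Let $\varphi$ be a deformation in a small closed ball of $\mathbb R^3$, whose projections on $\mathbb R^2$ and $\mathbb R$ are $B$ and $I$. For $t\in I$, put
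$$L_t:=\{y:(y,t)\in\varphi(K\times\mathbb R)\}.$$
Repeat Step 2 with the degrees $\deg(\varphi,P_i\times I',(y,t))$, where $I'\supset I$ is a bounded open interval, and likewise for $O$. This gives (4.4) with $L_t$ in place of $\varphi(K)$.

Since $K$ is rectifiable, integration over $t\in I$ and the coarea formula give the hypothesis of Theorem 2.3(b). The tangent cone of $K\times\mathbb R$ at $(x_0,0)$ is invariant under vertical translations. So it is a vertical plane or a cone of type $\mathbb Y$ with vertical edge. A horizontal section gives one $C^{1,\beta}$ arc, or three such arcs meeting at $120^\circ$. ∎

Theorem 1.1 contains no hypothesis on the opening. The next lemma supplies the lower bound needed to start the iteration.

**Lemma 4.3.** *There is $c_1\in(0,\varepsilon_1]$ with the following property. Let $(x,r)$ be $c_1$-small, and let $y,z\in D(x,r)$ be unrelated points in the same component of $\Omega\setminus K$. Then $\sup_{B_r(x)}|a_y-a_z|\ge c_1\sqrt r$.*

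*Proof.* Take counterexamples with $(x,r)=(0,1)$ and $c_1=1/k$. Subtracting a rigid motion from $u_k$, assume that $a_{y_k}=0$. Along a subsequence, $K_k$ converges to a cone $Z$, with $y_k\in U_i$, $z_k\in U_j$ and $i\ne j$. By Korn's inequality, $u_k\to0$ in $L^2_{\rm loc}(U_i\cup U_j)$.

Choose $\xi$ on the common face of $U_i$ and $U_j$ so that $B_2(\xi)$ meets no other chamber. For small $t>0$, let $V$ be the closed $t$-neighbourhood of $Z\cap\partial B_1(\xi)$. Then $\mathcal H^{n-1}(\partial V)\le Ct$. Let $\eta$ be a smooth cut-off with $\eta=0$ on $B_1(\xi)$ and $\eta=1$ outside $B_{1+t/2}(\xi)$. Set
$$v_k:=\eta\,u_k(1-\chi_V),\qquad L_k:=(K_k\setminus B_1(\xi))\cup\partial V .$$

We check that this is a competitor in $B_2(\xi)$ for large $k$. Consider a path in $\Omega_k\setminus L_k$ with endpoints outside $B_2(\xi)$. It avoids $V$, and it can meet $K_k$ only in $B_1(\xi)$. If it enters that ball, it enters and leaves through $\partial B_1(\xi)\setminus V$. For large $k$ this set lies in a single component of $\Omega_k\setminus K_k$, namely that of $y_k$ and $z_k$. So the endpoints are not separated by $K_k$.

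The set $\{\nabla\eta\ne0\}\setminus V$ is relatively compact in $U_i\cup U_j$. Hence the elastic energy of $v_k$ in $B_2(\xi)$ tends to zero. Almost minimality gives
$$\limsup_k\mathcal H^{n-1}(K_k\cap B_1(\xi))\le Ct .$$
For small $t$ this contradicts (2.3), because $\xi$ is a limit of points of $K_k$. ∎

*Proof of Theorem 1.1.* Take $\varepsilon_0\le\min\{c_1,16^{1-n}\varepsilon_3\}$, to be reduced in Step 1. For all small $s$, the pair $(x_0,s)$ is $\varepsilon_0$-small. Since $B_t(x)\subset B_{16t}(x_0)$ when $|x-x_0|\le15t$, it follows that for all small $s$
$$(x,s)\text{ is $\varepsilon_3$-small whenever }x\in K,\ |x-x_0|\le15s. \tag{4.5}$$
Below, $r$ denotes a small radius of the form $2^{-j}$.

**Step 1: The opening diverges.** Let $A(r):=r^{1/2}\sup_{y\in D(x_0,r)}|\nabla a_y|$. Lemma 3.1(b) gives
$$A(r)\le2^{-1/2}A(2r)+C\sqrt{\varepsilon_0},$$
so $A(r)\le C\sqrt{\varepsilon_0}$ for small $r$. Thus, for $y,z\in D(x_0,r)$, the oscillation of $a_y-a_z$ on $B_r(x_0)$ is at most $C(\varepsilon_0r)^{1/2}$. If $\varepsilon_0$ is small, Lemma 4.3 gives $J(x_0,r)\ge c_1/2$.

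We may also assume that $C_0\sqrt{\varepsilon_0}\le c_1/20$. Then (3.1) gives $J(x_0,r/2)\ge\frac65J(x_0,r)$, and so $J(x_0,r)\to\infty$. Applying (3.1) with $s=32r$, we obtain for small $r$
$$J(x,r)\ge1/\varepsilon_3,\quad N(x,r)\le N(x_0,32r)\qquad\text{if }x\in K,\ |x-x_0|\le15r. \tag{4.6}$$
Also by (3.1), $N(x_0,r)$ is eventually constant. Call its value $N_0$.

**Step 2: The case $N_0\le3$.** By (4.5), (4.6) and Proposition 4.1, for small $r$ all points of $K\cap B_r(x_0)$ are stable below $r$. Proposition 4.2 gives alternative (1).

**Step 3: The case $N_0=4$.** Here $n=3$. Let $x\in K$ with $4r\le|x-x_0|\le15r$. If $N(x,r)=4$, then by Lemma 3.1(a) both $B_r(x)$ and $B_r(x_0)$ meet four chambers of the cone associated with $(x_0,32r)$. By (2.2), $|x-x_0|<2\sqrt3\,r$, which is false. So $N(x,r)\le3$, and $x$ is stable below $r$ by Proposition 4.1.

Every $x\in K\setminus\{x_0\}$ near $x_0$ satisfies $5r\le|x-x_0|\le10r$ for some small dyadic $r$. All points of $K\cap B_r(x)$ are then stable below $r$. By Proposition 4.2, $x$ is as in (1).

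Moreover, $(x,s)$ is $\varepsilon_2$-small for all $x\in K$ near $x_0$ and all small $s$. This follows from (4.5) if $15s\ge|x-x_0|$, and from stability otherwise. So all these pairs are good. After rescaling, Theorem 2.3(c) gives a bi-Hölder homeomorphism $f$ which maps a cone $Z$ onto $K$ near $x_0$.

By Lemma 3.3, $(x_0,r)$ is separated for small $r$. By Lemma 3.1(b), the four classes at any smaller dyadic radius are joined in $B_r(x_0)\setminus K$ to the four classes of $D(x_0,r)$, bijectively. Hence $x_0$ lies in the closure of four distinct components of $B_r(x_0)\setminus K$. It follows that every small ball around $f^{-1}(x_0)$ meets four chambers of $Z$. So $Z$ is of type $\mathbb T$, with vertex $f^{-1}(x_0)$. This is alternative (2). ∎

*Proof of Theorem 1.2.* We may assume that $x_0=0$ and $r=1$.

**Step 1: Regularity.** We claim that there are $\varepsilon>0$ and $j_0\ge10$ such that the hypotheses force every $x\in K\cap B_{3/4}$ to be stable below $2^{-j_0}$.

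Otherwise take counterexamples with $\varepsilon=1/k$ and $j_0=k$, at points $x_k\to x$. By Theorem 2.2, a subsequence converges in $B_1$ to $(u,Z\cap B_1)$, where $Z$ is of type $\mathbb Y$ with vertex $0$. Competitors with the same crack show that $u$ minimises the elastic energy in each chamber. By Korn's inequality and Lemma 2.6, $\omega(x,t)\to0$ as $t\to0$. Since the energies converge, there is a fixed small dyadic $s$ such that $(x_k,s)$ is $\varepsilon_3$-small for large $k$.

For large $k$, unrelated points of $D_k(x_k,s)$ lie in different chambers of $Z$, so $N_k(x_k,s)\le3$. By Korn's inequality and (2.3), the rigid motions of $u_k$ at points of $D_k(x_k,s)\cap U_i$ stay at bounded distance from $a_k^i$. Hence $J_k(x_k,s)\to\infty$. Proposition 4.1 shows that $x_k$ is stable below $s$, and so below $2^{-k}$ for large $k$. This contradiction proves the claim.

Proposition 4.2, applied around each point of $K\cap B_{1/2}$, gives the regularity and the decay at small radii. At radii larger than $2^{-j_0}$ the decay estimate follows from (2.3).

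**Step 2: Existence of a junction.** Put $s:=2^{-j_0}$ and assume that $\varepsilon\le s/100$. Let $y\in B_{1/2}\setminus K$. There is a point $y^*$ with
$$|y^*-y|<2s,\qquad\delta(y^*)>s/10,\qquad|a_y(y)-a_{y^*}(y)|\le C .$$
Indeed, take $y^*=y$ if $\delta(y)\ge s/8$. Otherwise apply Lemma 3.2 with radius $s$, centred at a point of $K$ nearest to $y$.

Let $U_i$ be the chamber containing $y^*$. Then $\operatorname{dist}(y,U_i)<2s$. Korn's inequality in the convex set $\{\xi\in U_i\cap B_1:\operatorname{dist}(\xi,Z)>s/50\}$ gives $|a_y(y)-a^i(y)|\le C$. If $\varepsilon$ is small enough, this inequality determines $i=i(y)$ uniquely, and $i(y)$ is locally constant.

Let $F_i$ be the closure of $\{y:i(y)=i\}$. The sets $F_1,F_2,F_3$ cover the triangle with vertices $p_1/2,p_2/2,p_3/2$, and each $F_i$ lies within distance $2s$ of $U_i$. Hence $p_i/2\in F_i$, and the side $[p_i/2,p_j/2]$ lies in $F_i\cup F_j$. By the Knaster–Kuratowski–Mazurkiewicz lemma, the three sets have a common point in the triangle. This point belongs to $K$ and is not of type $\mathbb P$. So it is of type $\mathbb Y$. ∎

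**Remark 4.4.** In the proof of the decay, the restriction $N\le3$ serves only to apply Lemma 2.6. Suppose that, for a given $W$, the conclusion of that lemma also holds in the chambers of all cones of type $\mathbb T$. Then the restriction can be dropped, and the same proof gives a $C^{1,\beta}$ diffeomorphism in Theorem 1.1(2). This is a linear question about the vertex exponents of the traction problem in a trihedral cone. We have not answered it, even for isotropic $W$.

## References

[AFH] L. Ambrosio, N. Fusco, J. E. Hutchinson, *Higher integrability of the gradient and dimension of the singular set for minimisers of the Mumford–Shah functional*, Calc. Var. PDE 16 (2003).

[BIL] J.-F. Babadjian, F. Iurlano, A. Lemenant, *Partial regularity for the crack set minimizing the two-dimensional Griffith energy*, J. Eur. Math. Soc. 24 (2022).

[Bon] A. Bonnet, *On the regularity of edges in image segmentation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 13 (1996).

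[CC] A. Chambolle, V. Crismale, *Equilibrium configurations for nonhomogeneous linearly elastic materials with surface discontinuities*, arXiv:2006.00480.

[CCI] A. Chambolle, S. Conti, F. Iurlano, *Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy*, J. Math. Pures Appl. 128 (2019).

[CFI] S. Conti, M. Focardi, F. Iurlano, *Existence of strong minimizers for the Griffith static fracture model in dimension two*, Ann. Inst. H. Poincaré Anal. Non Linéaire 36 (2019).

[D1] G. David, *Singular Sets of Minimizers for the Mumford–Shah Functional*, Birkhäuser, 2005.

[D2] G. David, *Hölder regularity of two-dimensional almost-minimal sets in $\mathbb R^n$*, Ann. Fac. Sci. Toulouse Math. 18 (2009).

[D3] G. David, *$C^{1+\alpha}$-regularity for two-dimensional almost-minimal sets in $\mathbb R^n$*, J. Geom. Anal. 20 (2010).

[DDT] G. David, T. De Pauw, T. Toro, *A generalization of Reifenberg's theorem in $\mathbb R^3$*, Geom. Funct. Anal. 18 (2008).

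[FLS1] M. Friedrich, C. Labourie, K. Stinson, *An epsilon-regularity result for Griffith almost-minimizers in the plane*, arXiv:2310.07670.

[FLS2] M. Friedrich, C. Labourie, K. Stinson, *Strong existence for free discontinuity problems in linear elasticity*, arXiv:2402.09396.

[KMR] V. A. Kozlov, V. G. Maz'ya, J. Rossmann, *Spectral Problems Associated with Corner Singularities of Solutions to Elliptic Equations*, Amer. Math. Soc., 2001.

[Lab] C. Labourie, *Uniform rectifiability of brittle fractures in linear elasticity*, arXiv:2602.20381.

[Lem] A. Lemenant, *Regularity of the singular set for Mumford–Shah minimizers in $\mathbb R^3$ near a minimal cone*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 10 (2011).

[LL1] C. Labourie, A. Lemenant, *Epsilon-regularity for Griffith almost-minimizers in any dimension under a separating condition*, arXiv:2211.16180.

[LL2] C. Labourie, A. Lemenant, *Uniform concentration property for Griffith almost-minimizers*, arXiv:2312.03614.

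[LLN] C. Labourie, A. Lemenant, M. Nahon, *Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula*, arXiv:2611.09562.

[Sav] G. Savaré, *Regularity results for elliptic equations in Lipschitz domains*, J. Funct. Anal. 152 (1998).

[Str] A. N. Stroh, *Steady state problems in anisotropic elasticity*, J. Math. and Phys. 41 (1962).

[Tay] J. E. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).
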